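\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbf H}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Nonabelian Selmer sets over function fields]{Nonabelian Selmer sets and the section conjecture for hyperelliptic and plane curves over function fields}
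\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $g\ge2$ or $n\ge4$, and a finite field $\F_q$ of sufficiently large characteristic. We prove that Grothendieck's section conjecture holds for $100\%$ of the hyperelliptic curves of genus $g$, and for $100\%$ of the plane curves of degree $n$, over $\F_q(t)$. These curves have no Galois sections, not even geometrically pro-$\ell$ ones, although most of them have points everywhere locally. The obstruction comes from a single nonabelian \'etale cover, whose degree depends only on $g$ or $n$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
For curves of genus at least two, the main use of Selmer averages is to control rational points. The averages of Bhargava--Gross \cite{BG13} and Shankar--Wang \cite{SW18}, combined with Chabauty's method, show that most pointed hyperelliptic curves of large genus have no unexpected points \cite{PS14,SW18}. Without a marked point there is the following result of Bhargava.

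\begin{theorem}[see \cite{Bha13}]
Order the curves $y^2=f(x,z)$ of genus $g$ over $\Q$ by height. The lower density of those with no everywhere locally soluble two-covering tends to $1$ as $g\to\infty$.
\end{theorem}

Selmer averages over function fields are studied in \cite{HLN14,Dao18,BSW26}, and Dao \cite{Dao18} asks for the consequences for rational points. In a fixed genus these methods do not reach density one. One does not expect any abelian descent of bounded exponent prime to the characteristic to reach it.

We show that a \emph{nonabelian} descent of bounded degree does, and that it excludes Galois sections as well as points. Let $K=\F_q(t)$. We treat two families of curves $C_f$ of genus $g\geq2$. Each is parametrized by an affine space $A$ of forms, and comes with an integer $w$ and a prime $\ell$.
\begin{itemize}
\item[(H)] $f$ is a binary form of degree $2g+2$, $C_f$ is $y^2=f(x,z)$, and $w=\ell=2$.
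\item[(P)] $f$ is a ternary form of degree $n\ge4$, $C_f$ is $f=0$, and $w=1$. Here $\ell$ is an odd prime dividing $n$, or $\ell=2$ and $4\mid n$.
\end{itemize}
Let $\Delta$ be the discriminant. For $d$ divisible by $w$, put
\[
\mathcal A_d=\{f\in A\otimes H^0(\PP^1_{\F_q},\cO(d)) : \Delta(f)\ne0\}.
\]

Let $\pi$ be the pro-$\ell$ completion of a surface group of genus $g$, and let $G$ be the quotient of $\pi$ by an open characteristic subgroup. A \emph{$G$-covering} of $C/K$ is a finite \'etale $C'\to C$ that becomes, over $\overline K$, the connected cover defined by $\pi\to G$. The everywhere locally soluble $G$-coverings form the $G$-Selmer set of $C$. We call $C'$ \emph{weakly locally soluble} if, for every place $v$, it has a point over an extension of $K_v$ of degree prime to $\ell$.

\begin{theorem}\label{main1}
For each family \textup{(H)} or \textup{(P)} there are a quotient $G$ as above and a constant $p_0$ such that, for every $q$ of characteristic at least $p_0$,
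\[
\lim_{d\to\infty}\frac{\#\{f\in\mathcal A_d : C_f\text{ has a weakly locally soluble $G$-covering}\}}{\#\mathcal A_d}=0 .
\]
In particular the $G$-Selmer set is empty for $100\%$ of the curves.
\end{theorem}

In characteristic $p$, the section conjecture predicts that every splitting of
\begin{equation}\label{fes}
1\to\pi_1(C_{\overline K})\to\pi_1(C)\to\mathrm{Gal}_K\to1
\end{equation}
comes from a unique point of $C$ over the perfect closure of $K$.

\begin{theorem}\label{main2}
Let $q$ have characteristic at least $p_0$. For $100\%$ of the curves in \textup{(H)} or \textup{(P)}, the sequence \eqref{fes} does not split, even after $\pi_1(C_{\overline K})$ is replaced by its maximal pro-$\ell$ quotient. Hence these curves satisfy the section conjecture.
\end{theorem}

If $\Delta(f)$ is squarefree, then all reductions of $C_f$ are geometrically integral, so for large $q$ the curve has points everywhere locally. Such $f$ have density $1-O(1/q)$ by \cite{Poo03}. The obstruction is therefore global.

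The section conjecture is known for generic curves \cite{Hai11,LLSS}, for curves with a local obstruction \cite{Sti10,LLSS}, and for some curves with a global abelian obstruction \cite{HS09}. We know of no earlier density-one result in these families. Creutz and Voloch \cite{CV23} prove that the Brauer--Manin obstruction is the only one for non-isotrivial curves of genus at least two over global function fields. Their proof uses inseparable descents, which a splitting of \eqref{fes} does not provide.

The proof rests on three points.
\begin{itemize}
\item At a place of nodal reduction, local points see only the fundamental group of the complement of the vanishing cycle. In a deep nilpotent quotient of $\pi$, this is much smaller than the group of inertia invariants. As a result, a soluble covering carries a certain local structure, which we call a label, in many different ways. A typical discriminant has about $\log d$ prime factors, so one soluble covering gives a large power of $d$ labelled coverings.
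\item The average number of labelled coverings is at most a much smaller power of $d$. We deduce this from homological stability, following the strategy of Ellenberg, Venkatesh and Westerland \cite{EVW16}. Our spaces have large codimension in Hurwitz spaces, so the theorems of \cite{EVW16,LL25} do not apply. We work directly in characteristic $p$, with Drinfeld's local models \cite{Dri02}. Artin vanishing plays the role of the connectivity estimates of \cite{GKRW}; compare \cite{KS20}.
\item Stability of the set of connected components replaces a monodromy computation. We prove it by polynomial approximation, using Segal's juxtaposition of rational functions \cite{Seg79}.
\end{itemize}
The constant $p_0$ is not explicit. We prove nothing for small characteristic, for number fields, or for families with a marked point such as that of \cite{Dao18}.

In \S\ref{s1} we define $G$ and the labels and carry out the local analysis. In \S\ref{s2} we restate the counting problem as a bound for Betti numbers. The geometric ingredients are in \S\ref{s3}, the stability theorem is in \S\ref{s4}, and the main theorems are proved in \S\ref{s5}.

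\subsection*{Notations and assumptions}
The polynomial $\Delta$ is irreducible and homogeneous, of degree $\delta$. Let $D$ be its zero locus, $D'$ the smooth locus of $D$, $A^\circ=A\setminus D$ and $A'=A^\circ\cup D'$. Let $\cC\to A'$ be the universal curve and $\cC^\circ$ its restriction to $A^\circ$. The space $\cC$ is smooth, and its fibres over $D'$ are irreducible with one node. Cohomology has $\Q_\ell$-coefficients. Positive characteristics are always assumed large in terms of the family and the integer $k$ of \S\ref{ssG}.

\section{Curves over function fields and their coverings}\label{s1}
\subsection{Sections and $G$-coverings}
The following adapts an argument of Stix \cite{Sti10}, which builds on work of Lichtenbaum.

\begin{lemma}\label{stix}
Let $G\ne1$. If the geometrically pro-$\ell$ version of \eqref{fes} splits, then $C$ has a weakly locally soluble $G$-covering.
\end{lemma}
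\begin{proof}
The image of the splitting and $\ker(\pi\to G)$ generate an open subgroup. It defines a $G$-covering $C'$ whose own pro-$\ell$ sequence splits. The genus $g'$ of $C'$ satisfies $\ell\mid g'-1$.

Work over $K_v$, and let $J$ be the Jacobian of $C'$. The splitting gives a form of the multiplication-by-$\ell^i$ cover of $\mathrm{Pic}^1_{C'}$ for every $i$. So $[\mathrm{Pic}^1_{C'}]$ is divisible by every $\ell^i$ in $H^1(K_v,J)$. The $\ell$-primary part of this group is finite by Tate duality, since $J(K_v)$ has an open pro-$p$ subgroup. Hence there is a Galois-invariant divisor class of degree $m$ prime to $\ell$, and we may take $m>2g'-2$. Its linear system is a Severi--Brauer variety of dimension $m-g'$. It has a point over an extension of degree dividing $m+1-g'$, which is prime to $\ell$. Thus $C'$ has a closed point of degree prime to $\ell$.
\end{proof}

\subsection{The group $G$}\label{ssG}
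Let $\pi_k$ be the Zassenhaus filtration of $\pi$ and $L_k=\pi_k/\pi_{k+1}$. By \cite{Lab70,Qui68}, $\bigoplus L_k$ is a restricted Lie algebra generated by $L_1=H_1(C,\F_\ell)$, with enveloping algebra
\[
\mathsf U=\F_\ell\langle a_1,b_1,\dots,a_g,b_g\rangle\big/\big(\textstyle\sum[a_i,b_i]\big).
\]
The words not containing $b_ga_g$ form a basis, so $\mathsf U$ has Hilbert series $1/(1-2gz+z^2)$.

Fix $k\ge1$; it will be chosen in \S\ref{s5}. The group $\pi_1(\cC^\circ_\Q)$ acts on $\pi/\pi_{k+2}$ by conjugation. Let $\Lambda$ be its image in $\mathrm{Aut}(\pi/\pi_{k+2})$, let $G\subset\Lambda$ be the image of $\pi$, and put $\Gamma=\Lambda/G$ and $e=w|\Lambda|$. The kernel of $\Lambda\to\GL(L_1)$ is an $\ell$-group. The Frattini quotient of $G$ is $L_1$, and $\pi_k\to G$ factors through $L_k$.

We obtain a $\Lambda$-torsor $\cT\to\cC^\circ$ and a $\Gamma$-torsor $T\to A^\circ$, with $\cT/G=\cC^\circ\times_{A^\circ}T$. They spread out to all large characteristics. The torsor $T$ is equivariant for $f\mapsto\kappa^wf$, because this action of $\Gm$ lifts to $\cC^\circ$.

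A \emph{lift} of a $\Gamma$-torsor is a $\Lambda$-torsor with an identification of its quotient by $G$ with the given torsor. If $C'\to C_f$ is a $G$-covering, the pullback of $\cT$ to $C'$ is geometrically trivial. So it comes from a $\Lambda$-torsor $\cP$ over $K$, which is a lift of $f^*T$.

Over $\C$, let $\Pi$ be the topological fundamental group of $A^\circ$, and put $\widetilde\Pi=\Pi\times_\Gamma\Lambda$. The next lemma is where we use the absence of a marked point. Automorphisms are used in a similar way in \cite{LLSS}.

\begin{lemma}\label{frattini}
A subgroup of $\widetilde\Pi$ that surjects onto $\Pi$ is all of $\widetilde\Pi$.
\end{lemma}
\begin{proof}
The vanishing cycles are conjugate and span $L_1$, so $L_1$ is an irreducible $\Pi$-module by the Picard--Lefschetz formula. A proper subgroup surjecting onto $\Pi$ would therefore split the induced extension of $\Pi$ by $L_1$.

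The connected group $\mathbf G=\GL_3$, respectively $\GL_2/\mu_{g+1}$, acts on $\cC^\circ\to A^\circ$, and $\pi_1(\mathbf G)$ maps centrally to both fundamental groups. On $\pi_1(\mathbf G)$, a splitting differs from this central map by invariant vectors of $L_1$, which are zero. So the splitting descends to the quotient stacks by $\mathbf G$. Then, for any finite $F\subset\mathbf G$ fixing a smooth member $C$, the extension of $F$ by $L_1$ induced by $\pi_1^{\rm orb}(C/F)$ splits. It suffices to find $F$ such that $\pi_1^{\rm orb}(C/F)\to F$ lifts to a nonsplit central extension $\widehat F$ of $F$ by $\Z/\ell$.

For (P), take $F=\mu_n^2$ acting on the Fermat curve. The orbifold group is the $(n,n,n)$ triangle group. Let $\widehat F$ be the Heisenberg extension, which has exponent $n$ because $\ell\mid\binom n2$.

For (H) with $g$ odd, take the free involution $(x,y)\mapsto(-x,-y)$ of $y^2=x^{2g+2}+1$, and $\widehat F=\Z/4$.

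For (H) with $g$ even, take the quaternion group $F\subset\mathrm{SL}_2$ acting on $y^2=xz(x^{2g}-z^{2g})$, and $\widehat F=\Z/4\rtimes\Z/4$. The quotient has genus $0$, and both lifts of a nontrivial element of $F$ have the same order as that element. So the standard generators of the orbifold group can be lifted with product one.
\end{proof}

\subsection{Labels at nodal places}
Let $\overline T\to A'$ and $\overline\cT\to\cC$ be the normalizations. Let $X_0$ be the set of geometric components of the preimage of $D'$ in $\overline T$. Each has a canonical inertia homomorphism $\mu_e\to\Gamma$. Let $X_1$ be the set of geometric components of the preimage in $\overline\cT$ of $\cC|_{D'}$ minus its nodes. The group $G$ is transitive on the fibres of $X_1\to X_0$.

Call $\iota:\mu_e\to\Lambda$ \emph{allowed} for $x\in X_1$ if it lifts the inertia homomorphism of the image $\bar x\in X_0$ and fixes some point of the closure of $x$ above a node. By Abhyankar's lemma, such a point lies on exactly one branch above each branch of the node, so $\iota$ fixes $x$. Put
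\[
X=\{(x,\iota):\iota\text{ allowed for }x\}\ \sqcup\ \{(\bar x,\iota):\iota\text{ allowed for }x\}.
\]
These sets have commuting actions of $\Lambda$ and $\mathrm{Gal}_\Q$, and we spread them out as finite \'etale schemes.

\begin{lemma}\label{sizes}
\begin{itemize}
\item[(i)] $G$ has at most $s_k=4\ell^2(k+2)^2$ orbits on each fibre of $X\to X_0$.
\item[(ii)] The stabilizer in $L_k$ of any $x\in X_1$ has dimension at most $(2g-1)^{k+2}+1$.
\item[(iii)] Put $r_k=\dim L_k/|\GL(L_1)|-(2g-1)^{k+2}-1$. Then $\limsup_k r_k/s_k=\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
We work over $\C$.

(i) The stabilizer of a point above a node is abelian. It is generated by the Dehn twist and by conjugation by the vanishing cycle. Both are killed by the exponent of $\pi/\pi_{k+2}$, which is at most $\ell(k+2)$. The points above nodes form a finite \'etale cover of the boundary of $\overline T$, so we may work over one point of $\bar x$. There the pairs (point above the node, branch through it) form two $G$-orbits. Each part of $X$ thus contributes at most $2\ell^2(k+2)^2$ orbits.

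(ii) The geometric stabilizer of $x$ is the image of the fundamental group of a punctured tubular neighbourhood of $\cC|_{D'}$ minus its nodes. This neighbourhood fibres over that of $D'$, with fibre the complement of a vanishing cycle. So the stabilizer preserves the image $H$ in $\pi/\pi_{k+2}$ of the fundamental group of this fibre. That group is free of rank $2g-1$, so $\log_\ell|H|\le(2g-1)^{k+2}$. We may assume that it contains $a_1$.

If $z\in L_k$ fixes $x$, then $[z,a_1]\in H\cap L_{k+1}$. Left and right multiplication by $a_1$ preserve the monomial basis of $\mathsf U$, so the centralizer of $a_1$ is $\F_\ell[a_1]$. Hence $z\mapsto[z,a_1]$ has a kernel of dimension at most one on $L_k$.

(iii) The Hilbert series of $\mathsf U$ equals $\prod_k\big((1-z^{\ell k})/(1-z^k)\big)^{\dim L_k}$. Comparing radii of convergence gives $\limsup(\dim L_k)^{1/k}\ge g+\sqrt{g^2-1}>2g-1$.
\end{proof}

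\begin{definition}
Suppose $\mathrm{ord}_v\Delta(f)=1$, so that $f$ meets $D'$ transversally at $v$. Let $\cP$ be a lift of $f^*T$ over $K_v$. Specialization gives a map $\cP(K_v^{\rm sep})\to X_0$. A \emph{label} of $\cP$ is a $\Lambda$-equivariant lift of this map to $X$, whose second component at each point is the inertia homomorphism of $\cP$ at that point. It is \emph{rational} if it is Galois equivariant.

We call $v$ \emph{split} for $f$ if, in addition, the branches of the node are rational and $\mathrm{Gal}_{K_v}$ acts on $L_1$ through an $\ell$-group.
\end{definition}

\begin{proposition}\label{local}
Let $\cP$ be the lift attached to a weakly locally soluble $G$-covering of $C_f$.
\begin{itemize}
\item[(i)] If $\mathrm{ord}_v\Delta(f)=0$, then $\cP$ is unramified at $v$.
\item[(ii)] If $\mathrm{ord}_v\Delta(f)=1$, then $\cP$ has a rational label at $v$.
\item[(iii)] If $v$ is split, then $\cP$ has at least $\ell^{r_k}$ rational labels at $v$.
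\end{itemize}
\end{proposition}
\begin{proof}
A point of the covering over an extension $L/K_v$ of degree prime to $\ell$ gives $P\in\cC(\cO_L)$ and an isomorphism of lifts $\cP_L\cong P^*\cT$. In all three cases inertia acts on $\cP$ through an $\ell$-group. Its image is therefore the same over $L$ as over $K_v$. This proves (i).

For (ii), each point of $\cP$ specializes to a point of $\overline\cT$, which is fixed by its inertia homomorphism $\iota$. That point either lies above a node, or lies on a component $x$ which $\iota$ then fixes pointwise. In both cases $\iota$ is allowed for a component through it. Sending the point of $\cP$ to $(\bar x,\iota)$ gives a label. It involves no choices, so it is rational.

For (iii), choose a branch if $P$ specializes to the node. Specialization then gives a $\mathrm{Gal}_L$-equivariant map $\theta:\cP(K_v^{\rm sep})\to X_1$, and $(\theta,\iota)$ is a label. Let $\Theta$ be the set of all $\Lambda$-equivariant lifts to $X_1$ of the map to $X_0$. The geometric automorphism group $\mathcal G\cong G$ of the lift $\cP$ is transitive on $\Theta$. Since $v$ is split, $\mathrm{Gal}_{K_v}$ acts on $\mathcal G$ through an $\ell$-group. The automorphisms of the transitive $\mathcal G$-set $\Theta$ also form an $\ell$-group. So $\mathrm{Gal}_{K_v}$ acts on $\Theta$ through an $\ell$-group, and it fixes $\theta$.

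The invariants of $\mathrm{Gal}_{K_v}$ in $L_k$ act by automorphisms of $\cP$ over $K_v$, and so permute the rational labels. A module over $\F_\ell$ for an $\ell$-group $F$ has invariants of at least $1/|F|$ times its dimension. By Lemma \ref{sizes}(ii), the orbit of $(\theta,\iota)$ has at least $\ell^{r_k}$ elements.
\end{proof}

\section{Hurwitz spaces and a connection to coverings}\label{s2}
Let $\Omega$ be an algebraically closed field. Fix $f_0\in A^\circ(\Omega)$ and a point of $T$ above it, called the \emph{base point}. When working over $\Omega$, we replace $T$ by the component of this point, and we replace $\Gamma,\Lambda,X_0,X$ accordingly. Then $\Gamma$ is transitive on $X_0$, and $\Lambda$ has at most $s_k$ orbits on $X$. We call these orbits \emph{classes}.

\subsection{Cutting and pasting}
A \emph{configuration} is a monic polynomial $Q$ of degree $N$ together with some marked points of $\Aff^1$. It is \emph{separable} if the roots and marked points are all distinct. Over the space of separable configurations there is a finite \'etale Hurwitz scheme $\cH_X$. It parametrizes:
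\begin{itemize}
\item a $\Lambda$-torsor on the complement of the configuration in $\Aff^1$;
\item a \emph{framing}, that is, a trivialization over $\Omega((t^{-1/e}))$;
\item at each root of $Q$, an equivariant map from the fibre of the normalized cover to $X$, whose second component is the inertia homomorphism.
\end{itemize}
Over $\C$, with no marked points, the fibre is $X^N$ with the usual braid action. We define $\cH_{X_0}$ in the same way using $\Gamma$. The \emph{holonomy} of a framed torsor is its monodromy at $\infty$.

Consider a configuration over a strictly henselian normal local $\Omega$-scheme $\Sigma$, separable over a nonempty open subset $\Sigma^\circ$. It meets the closed fibre in points $x_1,\dots,x_r$, and so breaks into \emph{clusters} $Q_1,\dots,Q_r$. Write $\cH(Q)$ for the pullback to $\Sigma^\circ$ of $\cH_X$ or $\cH_{X_0}$. For a geometric point $\eta$ of $\Sigma^\circ$, the \emph{Milnor disc} $\mathbb D_i$ is the fibre over $\eta$ of the strict localization of $\Aff^1_\Sigma$ at $x_i$.

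\begin{lemma}\label{paste}
\begin{itemize}
\item[(i)] A torsor on $\Aff^1_\eta\setminus Q$ is equivalent to a torsor on the closed fibre minus the $x_i$, torsors on the $\mathbb D_i\setminus Q_i$, and identifications of the torsors they induce on the punctured henselian neighbourhoods of the $x_i$.
\item[(ii)] A choice of paths in the closed fibre gives $\cH(Q)\cong\prod_i\cH(Q_i)$. The $i$-th factor is determined up to conjugation by the restriction to $\mathbb D_i$.
\item[(iii)] Where the $i$-th factor has trivial holonomy, the cluster $Q_i$ can be removed canonically.
\end{itemize}
These operations are compatible with strict localization at other points of $\Sigma$, where the clusters may break up further.
\end{lemma}
\begin{proof}
Push forward the stack of torsors on $\Aff^1_\eta\setminus Q$ to $\PP^1_\Sigma$, and restrict to the closed fibre. By proper base change \cite[Ch.~VII]{Gir71}, this does not change the global sections. The order of the group is invertible. So, by local $1$-asphericity of smooth morphisms \cite[Exp.~XV]{SGA4} and Abhyankar's lemma at $\infty$, the restriction is the stack of torsors away from the $x_i$. Its stalk at $x_i$ is the groupoid of torsors on $\mathbb D_i\setminus Q_i$. This is (i).

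The prime-to-$p$ fundamental group of the punctured closed fibre is freely generated by suitable loops around the $x_i$. A framed torsor is therefore a collection of torsors on the $\mathbb D_i\setminus Q_i$, each trivialized at a boundary point. The same holds for each $Q_i$ alone, which gives (ii). For (iii), extend the torsor on the closed fibre across $x_i$. All these constructions are given by restriction to Milnor fibres. The Milnor fibres for a generization map to those for the closed point, and this gives the compatibility.
\end{proof}

\subsection{Spaces of lifts}
To allow arbitrary reduction at finitely many places, we use a \emph{decoration}. This consists of a monic $M\in\Omega[t]$ of degree $\mu\ge1$ and an $f_1\in A[t]$ of degree less than $\mu$, such that
\[
\gcd(\Delta(f_1),M)=M':=M/\mathrm{rad}(M).
\]
Write $M_\lambda$ and $M'_\lambda$ for these monic polynomials with their roots multiplied by $\lambda$. For $\lambda\in\Aff^1$, a polynomial $u$ of degree less than $\mu$, and $f\in A[t]$, consider the condition
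\begin{equation}\label{cong}
f\equiv\lambda^\mu u(t)f_1(t/\lambda)\pmod{M_\lambda}.
\end{equation}
It implies $M'_\lambda\mid\Delta(f)$. Put $\nu=\mu+2$. We treat simultaneously the \emph{plain} case, in which $M=1$, $\mu=\nu=0$, and $\lambda,u$ are absent.

For $m\ge\nu$, let $W_m$ be the affine space of $(\lambda,u,f)$ satisfying \eqref{cong}, with $f=t^mf_0+(\text{lower terms})$. To such a point we attach the configuration
\[
Q=\Delta(f)/\big(\Delta(f_0)M'_\lambda\big),\qquad N=\deg Q=\delta m-\deg M',
\]
whose marked points are $\lambda$ times the distinct roots of $M$. Let $U_m\subset W_m$ be the open set where the configuration is separable and $\lambda\ne0$.

The set $U_m$ is nonempty. For $m\ge\mu+2$, a double zero of $\Delta(f)$ at a given unmarked point is a condition of codimension two. For $m=1$, use that $\Delta$ is reduced.

Over $U_m$, the torsor $f^*T$, framed by the base point, is a section $\tau$ of $\cH_{X_0}$. Let $Y_m\to U_m$ be the finite \'etale cover of lifts of $\tau$ to $\cH_X$.

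\subsection{Restatement of the counting problem}
\begin{theorem}\label{betti}
There is a constant $B$, depending only on the family and on $k$, with the following property. In every large characteristic, and for every base point and decoration, there is a constant $c$ such that
\[
\dim H^j(Y_m)\le c\,B^jm^{s_k}\qquad\text{for all $j$ and $m$.}
\]
\end{theorem}

Let $\mathfrak m$ be an effective divisor on $\PP^1_{\F_q}$ supported on at least two places, one of which, $v_0$, has multiplicity one. Let $f_1\in A\otimes\cO_{\mathfrak m}$ satisfy $\mathrm{ord}_v\Delta(f_1)=\mathrm{ord}_v\mathfrak m-1$ for all $v$ in $\mathfrak m$. We say that $f\in\mathcal A_d$ has \emph{type} $(\mathfrak m,f_1)$ if $f|_{\mathfrak m}=uf_1$ for a generator $u$ of $\cO(d)|_{\mathfrak m}$, and $\Delta(f)$ is squarefree outside $\mathfrak m$. For such $f$, let $\omega(f)$ be the number of split places outside $\mathfrak m$.

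\begin{corollary}\label{count}
Suppose $q>4B^2$. Then $\sum_f\ell^{\,r_k\omega(f)}\ll d^{s_k}\,\#\mathcal A_d$, where the sum is over those $f\in\mathcal A_d$ of a fixed type for which $C_f$ has a weakly locally soluble $G$-covering.
\end{corollary}
\begin{proof}
The pairs $(u,f)$ as above form a smooth variety over $\F_q$ of dimension $d\dim A+O(1)$. It has a finite \'etale cover $V$, defined over $\F_q$, whose geometric points over $(u,f)$ are the isomorphism classes of lifts of $f^*T$ to the complement of $\mathfrak m\cup\{\Delta(f)=0\}$, with a label at each zero outside $\mathfrak m$. A lift has at most $|G|$ automorphisms. By Proposition \ref{local}, the sum is at most $|G|\cdot\#V(\F_q)$.

Over $\overline\F_q$, move a point of $v_0$ to $\infty$. The type then gives a base point and a decoration, independent of $d$. Let $Y_d^1\subset Y_d$ be the locus $\lambda=1$. Scaling $(u,f)$ by $w$-th powers gives a finite \'etale surjection $\Gm\times Y_d^1/G\to V$. Scaling $t$ gives $\Gm\times Y_d^1/G\cong Y_d/G$. Hence $\dim H^j(V_{\overline\F_q})\le\dim H^j(Y_d)$. The trace formula, Poincar\'e duality and Deligne's bounds give
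\[
\#V(\F_q)\le q^{\dim V}\sum_jq^{-j/2}\,c\,B^jd^{s_k}\le 2c\,d^{s_k}q^{\dim V}.\qedhere
\]
\end{proof}

\section{Ingredients of the proof of the main theorems}\label{s3}
\subsection{Local models}
Near a point with several large clusters, $W_m$ has too few parameters to deform the clusters independently. We embed it in a space that has enough.

Let $\cM_N$ be the scheme of tuples $(\lambda,u,Q,\bar f)$, where $Q$ is monic of degree $N$, the class $\bar f\in A[t]/(M_\lambda Q^2)$ satisfies \eqref{cong}, and
\[
\Delta(\bar f)/M'_\lambda\equiv Q\cdot(\text{a unit modulo }Q)\pmod{Q^2}.
\]
Lifting $\bar f$ to polynomials $f^+$ of degree at most a large fixed bound gives an affine bundle $\cM_N^+\to\cM_N$. By Hensel's lemma, $\cM_N^+$ is \'etale over the affine space of the $(\lambda,u,f^+)$. So $\cM_N$ is smooth, and it contains $W_m$ as a closed subvariety.

Suppose that at some point $Q=Q_1Q_2$ with $Q_2$ prime to $M_\lambda Q_1$. By the Chinese remainder theorem, $\cM_N$ is then \'etale locally the product of $\cM_{N_1}$ and the plain $\cM_{N_2}$, where $N_i=\deg Q_i$.

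Let $\jmath:U\to\cM_N$ be the open set where the configuration is separable and $\lambda\ne0$. For a geometric point $z$ of $W_m$, let $U_z$ be the preimage of $U$ in the strict localization of $\cM_N$ at $z$.

\begin{lemma}
The section $\tau$ extends uniquely to $U_z$.
\end{lemma}
\begin{proof}
Uniqueness holds because $U_z$ is connected and meets $U_m$. For existence, localize $\cM_N^+$ at the point above $z$ where $f^+=f$. Apply Lemma \ref{paste}(i) to $f^*T$ on the closed fibre and $(f^+)^*T$ on the Milnor discs. This gives a section extending $\tau$. It descends to $U_z$, since the map of strict localizations has geometrically connected fibres.
\end{proof}

Let $\cY_z\to U_z$ be the cover of lifts of $\tau$. Let $\mathcal L$ be the direct image on $U$ of the constant sheaf on the pullback of $\cH_X$. By uniqueness, the extensions of $\tau$ glue along $W_m$. They define a direct summand $\cK_m$ of $(R\jmath_*\mathcal L)|_{W_m}$, whose stalk at $z$ is $H^*(\cY_z)$. Put
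\[
Z_m=\{\lambda=0,\ u=0,\ f=t^\nu\phi f_0:\ \phi\text{ monic}\}\cong\Aff^{m-\nu}\subset W_m .
\]
Let $\cF_m^j$ be the $j$-th cohomology sheaf of $\cK_m|_{Z_m}$. At the origin $t^mf_0$, write $\cY(m)$ for $\cY_z$ and $H^j(m)$ for the stalk of $\cF_m^j$. Put $H^j(m)=0$ for $m<\nu$.

We stratify $Z_m$ by the multiplicities $m_x$ of the roots $x$ of $t^\nu\phi$. In the decorated case the root $0$ is distinguished. In products over the roots, the factor at $0$ is then decorated and all other factors are plain.

\begin{proposition}\label{fact}
\begin{itemize}
\item[(i)] \'Etale locally at any point, $\cF^*_m$ is the external product of the $\cF^*_{m_x}$ near their origins. The resulting decomposition by the degrees of the factors is canonical. The sheaves $\cF^j_m$ are lisse on the strata and constant on the smallest stratum.
\item[(ii)] $\cK_m\in{}^pD^{\ge\dim W_m}$, and $H^i_c(Z_m,\cK_m)=0$ for $i<m-\nu$.
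\end{itemize}
\end{proposition}
\begin{proof}
(i) The pair $(\cM_N,U)$ is locally a product over the clusters. So are the Hurwitz covers, by Lemma \ref{paste}(ii). At each cluster, $f$ is a translate of a point of $Z_{m_x}$ multiplied by a unit. Translation and multiplication by units are automorphisms of the local models. They preserve $\tau$ up to conjugation, since a unit is locally a $w$-th power. The K\"unneth formula \cite{Del77} gives the product decomposition. A change of paths conjugates each factor separately on each connected component, so it preserves degrees. Constancy on the smallest stratum follows from translation invariance in the plain case; in the decorated case that stratum is a point. The product decomposition then shows that the sheaves are lisse on every stratum.

(ii) The complex $R\jmath_*\mathcal L$ lies in ${}^pD^{\ge\dim\cM_N}$. Restriction to a Cartier divisor lowers this bound by at most one \cite[4.1.10]{BBD}. So its restriction to a smooth subvariety of dimension $r$ lies in ${}^pD^{\ge r}$. Apply Artin vanishing on the affine space $Z_m$.
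\end{proof}

\subsection{Comparison with the spaces of lifts}
\begin{proposition}\label{compare}
In the decorated case, $H^j(Y_m)\cong H^j(m)$ for $m\ge4\delta j+O_\mu(1)$.
\end{proposition}
\begin{proof}
Let $\cK'_m$ be the derived direct image of $\Q_\ell$ under $Y_m\to W_m$. The action $f\mapsto\kappa^mf(t/\kappa)$, $\lambda\mapsto\kappa\lambda$, $u\mapsto\kappa^{m-\mu}u(t/\kappa)$ contracts $W_m$ when $m\ge2\mu$. After $\kappa$ is replaced by $\kappa^e$, it lifts to $Y_m$. So the stalk of $\cK'_m$ at the origin is $H^*(Y_m)$.

There is a base change map $\cK_m\to\cK'_m$. At a point of $W_m$, write $Q=Q_1Q_2$, where $Q_2$ collects the simple roots of $Q$ that are not roots of $M_\lambda$. By Lemma \ref{paste}(ii), $U$ and $\mathcal L$ are locally pulled back from $\cM_{N_1}$. If $2N_1+\mu\le m$, then $f$ is arbitrary modulo $M_\lambda Q_1^2$, subject to \eqref{cong}. So the local map $W_m\to\cM_{N_1}$ is smooth, and the base change map is an isomorphism there.

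On the complementary closed set, $\Delta(f)$ is divisible by some $\prod_x(t-x)^{e_x}$ with all $e_x\ge2$ and $m/2-2\mu\le\sum e_x\le m$. The condition $(t-x)^{e_x}\mid\Delta(f)$ on jets has codimension at least $2$, since $D$ is reduced. It also has codimension at least $e_x/\delta$. Indeed, up to a constant, $\Delta$ is monic of degree $\delta$ in the coordinate along $f_0$, so that coordinate must agree with one of its $\delta$ roots to order $e_x/\delta$. Letting the points $x$ move, we get codimension at least
\[
\sum_x\big(\max(2,e_x/\delta)-1\big)\ge\sum_xe_x/(2\delta)
\]
among all $f=t^mf_0+\cdots$. Imposing \eqref{cong} loses at most $\mu\dim A$. So the closed set has codimension $c\ge m/(4\delta)-O_\mu(1)$ in $W_m$.

Both complexes lie in ${}^pD^{\ge\dim W_m}$, so their local cohomology along this set vanishes in degrees less than $c$. Their stalks therefore agree in degrees less than $c-1$.
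\end{proof}

\begin{proposition}\label{total}
In positive characteristic, $\sum_j\dim H^j(Y_m)\le B_0^m$, where $B_0$ depends only on the family and on $k$.
\end{proposition}
\begin{proof}
We use Katz's bound \cite[Theorem 12]{Kat01}: a closed subscheme of $\Aff^r$ defined by $r'$ equations of degree at most $c$ has $\sum_i\dim H^i_c\le3(2+c)^{r+r'}$.

By scaling we may set $\lambda=1$, and by duality we may use compact supports. The space $Y_m$ is open and closed in the pullback of $\cH_X$ to $U_m$, so we bound the latter. Each of its points gives a smooth cover $E\to\PP^1$. The direct image of $\cO_E$ has rank $|\Lambda|$ and is a sum of line bundles of degrees $O(m)$. Stratify by its splitting type; there are $m^{O(1)}$ strata.

Over a stratum, the isomorphisms with the split bundle form a torsor under a connected group of rank $|\Lambda|$. The total Betti number of the stratum is at most $m^{O(1)}$ times that of the torsor. To see this, pass to the quotient by a Borel subgroup and apply the Gysin sequence to each factor $\Gm$.

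A point of the torsor has $O(m)$ coordinates. They are the coefficients of $u$ and $f$, the multiplication table and unit of $\cO_E$, the matrices of $\Lambda$, and the idempotents of $\cO_E/Q$ that give the map to $X$. We record the framing as a lift to $E$ of $t=s^{-e}$ modulo $s^{e+1}$. The reduced scheme of such jets is a disjoint union of affine spaces, indexed by the framings.

The following conditions are a bounded number of identities in $\Omega[t]$, of bounded degree in the unknowns:
\begin{itemize}
\item the congruence \eqref{cong}, and the axioms for the algebra, the action, the idempotents and the jet;
\item the identity $\sum_{h\in\Lambda}h=\mathrm{Tr}$, which makes $E$ a torsor where it is \'etale;
\item the divisibility of $(Q\,\mathrm{rad}(M))^{|\Lambda|}$ by the discriminant of $E$.
\end{itemize}
Quotients in divisibilities are added as new, uniquely determined, unknowns.

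Smoothness of $E$ and separability of the configuration each say that certain minors generate the unit ideal. Each is thus the surjectivity of a map of split bundles on $\PP^1$, of bounded rank and degrees $O(m)$. After a twist of degree $O(m)$, the kernel has no $H^1$. We add as unknowns preimages of two sections generating the twisted unit ideal. They exist exactly when the map is surjective, and they form an affine bundle. Finally, the conditions on inertia are open and closed.

Affine bundles do not change total Betti numbers. We are left with $O(m)$ equations of bounded degree in $O(m)$ variables, and Katz's bound applies.
\end{proof}

\subsection{Stabilization maps}
Fix a class $\mathfrak c\subset X$. The \emph{weight} of a point of $\cH_X$ is the number of roots of $Q$ labelled in $\mathfrak c$. It is locally constant and additive over clusters, so it grades all our sheaves. In degree $m$ it is at most $\delta m$.

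\begin{definition}
A \emph{unit} of degree $a$, where $w\mid a$, is a connected component $b$ of the plain $\cY(a)$ that has trivial holonomy, has all its labels in $\mathfrak c$, and is preserved by the stabilizer $\Lambda^+\subset\Lambda$ of $\tau$.
\end{definition}

Let $\mathrm{add}:\Aff^1\times Z_{m-a}\to Z_m$ be $(y,f)\mapsto(t-y)^af$, and let $\mathrm{pr}$ be the second projection. A unit gives a map
\[
\epsilon:\mathrm{add}^*\cF^j_m\longrightarrow\mathrm{pr}^*\cF^j_{m-a}
\]
as follows. Suppose first that $f(y)\ne0$. Restrict to the part of $\cY_z$ whose factor at $y$ lies in $b$; this is well defined because $\Lambda^+$ preserves $b$. Remove the cluster at $y$ and divide by the $w$-th power $(t-y)^a$. This presents that part, locally, as the product of $b$ with the cover for $f$. Now project the K\"unneth factor $H^*(b)$ onto $H^0(b)=\Q_\ell$. The result does not depend on the paths, so these local maps glue. The map extends uniquely across $f(y)=0$, because the target is pulled back along the smooth map $\mathrm{pr}$ and the locus $f(y)\ne0$ is dense in every fibre.

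Let $\sigma:H^j(m)\to H^j(m-a)$ be the stalk of $\epsilon$ at the origin. By Lemma \ref{paste}, in the decomposition of Proposition \ref{fact}(i), $\epsilon$ acts only on the factor containing $y$. Removals at two points commute. The map $\epsilon$ lowers the weight by $\delta a$ and preserves the numbers of labels in the other classes.

\subsection{Connected components}
\begin{proposition}\label{comp}
In every large characteristic, and for every base point and class, there are a unit of degree $a$ and an integer $m_0$ such that $\sigma$ is injective on the part of the plain $H^0(m_0)$ of weight at least $m_0$. The integers $a$ and $m_0$ are bounded in terms of the family and $k$.
\end{proposition}
\begin{proof}
For fixed $a$ and $m_0$, the assertion concerns finitely many constructible sheaves and maps between them. By generic base change \cite{Del77}, it spreads out from a point of $T_\Q$ to a dense open subset of its closure in the integral model of $T$. By Noetherian induction, it suffices to work over $\C$.

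\emph{Step 1: words.} Write polynomials in $U_m$ as $\phi f_0+h$, with $h$ taking values in a fixed complement of $\C f_0$. To \emph{juxtapose} two of them, translate them far apart and form $\phi\phi'f_0+\phi'h+\phi h'$. Near each of the two groups of roots, this approximates a scalar multiple of the corresponding polynomial.

Fix a line in $U_1$, and call its lifts \emph{blocks}; these are elements of $X^\delta$. The lifts of a juxtaposition of $m$ copies of the line are the words of $m$ blocks. Every component of $Y_m$ contains a word. Call two words equivalent if they lie in the same component. A subword may be replaced by an equivalent one. Two adjacent subwords may be interchanged, with either one left unchanged and the other conjugated by its holonomy or the inverse.

Choose a block $\mathbf x$ with all its labels in $\mathfrak c$, and put $b=\prod_{h\in\Lambda^+}(h\mathbf x)^e$. The factors have trivial holonomy, so they commute, and $b$ defines a unit of degree $a=e|\Lambda^+|$. We will show:
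\begin{quote}
$(*)$ If a block $\mathbf y$ has a label in $\mathfrak c$, then some power of $\mathbf y$ is equivalent to a word beginning with $b$.
\end{quote}
A word of large weight contains many copies of one such block, and they can be moved to the front. So, for large $m_0$, every word of weight at least $m_0$ is equivalent to one beginning with $b$. By scaling, every component of $\cY(m_0)$ contains the germ of a component of $Y_{m_0}$. Since $\sigma$ is dual to multiplication by $b$ on components, $(*)$ implies the proposition.

\emph{Step 2: choosing arcs.} A \emph{leg} is a path in $A^\circ$ from $f_0$ to a small holomorphic disc transversal to $D'$. Let $\mathbf X_0$ be the set of homotopy classes of legs. Since $D'$ is connected, $\Pi$ is transitive on $\mathbf X_0$. The stabilizer of a leg surjects onto the stabilizer of its image in $X_0$. Hence $\widetilde\Pi$ is transitive on the part of $\mathbf X=\mathbf X_0\times_{X_0}X$ above $\mathfrak c$.

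Given a point of $Y_m$, each arc from a large positive real number to a root of $Q$ determines an element of $\mathbf X$ and a meridian in $\widetilde\Pi$. The $\delta$ meridians of $\mathbf y$ generate $\Pi$ by the Zariski--van Kampen theorem. So they generate $\widetilde\Pi$, by Lemma \ref{frattini}. Their product lies over the scalar loop in $\Pi$, which acts trivially on $\mathbf X_0$. This product therefore has finite order on $\mathbf X$, and positive words in the meridians already act transitively on the part above $\mathfrak c$.

Changing the system of arcs by braid moves, we can move an entry to the left past other entries. At each one we may either apply its meridian to the moving entry or leave the moving entry unchanged. Using a fresh copy of $\mathbf y$ for each letter, we can turn an entry above $\mathfrak c$ into any other. Repeat this in $\delta a$ separate groups of blocks. We obtain a polynomial $F_0$, with lift $\mathbf y^{m'}$, and $\delta a$ disjoint arcs whose classes in $\mathbf X$ are, in order, those of the standard arcs of a polynomial $F_1\in U_a$ with lift $b$.

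\emph{Step 3: approximation.} Let $S_0$ and $S_1$ be the stars formed by these two systems of arcs, with small closed discs at their tips. The legs are homotopic in pairs. So there are an isotopy of stars $S_\theta\subset\C$, for $0\le\theta\le1$, and a continuous family of maps $F_\theta:S_\theta\to A$ joining $F_0|_{S_0}$ to $F_1|_{S_1}$. Each $F_\theta$ is holomorphic on the discs, and meets $D$ only at their centres, transversally. The image of the centre of the star stays near the ray $\mathbb R_{>0}f_0$.

By Mergelyan's theorem and a partition of unity in $\theta$, the $F_\theta$ are uniformly approximated by a continuous family of polynomials, of degree less than some $m>\max(m',a)$. Add $\varepsilon t^mf_0$ to each, with $\varepsilon>0$ small.

At each end, juxtapose $F_0$ or $F_1$ with enough distant lines to reach degree $m$, and rescale by a positive constant. We can place the lines so that the result has leading coefficient $\varepsilon f_0$ and is close to $F_0$ on $S_0$, respectively to $F_1$ on $S_1$. Join it to the end of our family by a straight segment. The complement of $U_m$ is a complex hypersurface, so after a small perturbation we have a path in $\varepsilon U_m$ that stays close to $F_\theta$ on $S_\theta$.

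Lift this path starting from $\mathbf y^m$. The labels along the star do not change. So the lift ends at a word beginning with a $G$-conjugate of $b$, which is equivalent to $b$. This proves $(*)$.
\end{proof}

\section{Homological stability}\label{s4}
Fix a class, and a unit as in Proposition \ref{comp}. Put
\[
\rho_0=\delta m_0,\qquad\beta=4(\rho_0+\delta a),\qquad\alpha=5\beta .
\]
Let $\gamma=0$ in the plain case and $\gamma=\delta(\nu+2)$ in the decorated case. In complexes built from $\epsilon$ or $\sigma$, we shift the weights of the targets so that these maps are homogeneous.

\begin{theorem}\label{stab}
The map $\sigma:H^j(m)\to H^j(m-a)$ is bijective in weights greater than $\alpha(j+1)+\gamma$.
\end{theorem}

The argument below is run twice, first in the plain case and then in the decorated case.

\subsection{A Koszul complex}
Let $\mathrm{add}_c:\Aff^c\times Z_{m-ca}\to Z_m$ be the finite map that adds $c$ points of multiplicity $a$. Alternating sums of $\epsilon$ define a complex $\mathcal N^j_m$ on $Z_m$, whose term in degree $c\geq0$ is the sign-isotypic part of $(\mathrm{add}_c)_*\mathrm{pr}^*\cF^j_{m-ca}$.

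Only tuples of distinct points contribute to the stalks. So the stalk of $\mathcal N^*_m$ at any point is
\[
\bigotimes_x\big[H^*(m_x)\xrightarrow{\ \sigma\ }H^*(m_x-a)\big].
\]
Let $\kappa^{j,0}(m)$ and $\kappa^{j,1}(m)$ be the kernel and cokernel of $\sigma$ on $H^j(m)$. Let $\cE^{j,c}_m$ be the $c$-th cohomology sheaf of $\mathcal N^j_m$. Its stalks are
\begin{equation}\label{stalk}
\bigoplus_{\sum j_x=j,\ \sum c_x=c}\ \bigotimes_x\kappa^{j_x,c_x}(m_x),
\end{equation}
and cospecialization acts factor by factor.

Write $\bH^i=H^i_c$ in the plain case and $\bH^i=H^{i-2}_c$ in the decorated case. Put $E^{i,j}_m=\bH^i(Z_m,\cF^j_m)$. The symmetric group acts trivially on $H^*_c(\Aff^c)$, so the terms of $\mathcal N_m^j$ with $c\ge2$ are acyclic. We get an exact sequence
\begin{equation}\label{les}
E^{i-3,j}_{m-a}\to\bH^i(\mathcal N^j_m)\to E^{i,j}_m\to E^{i-2,j}_{m-a}.
\end{equation}

The smallest stratum is a line in the plain case and a point in the decorated case, and it contributes only to $\bH^2$. A stratum with $r$ clusters is finitely covered by an ordered configuration space, which is smooth and affine. By Artin vanishing, a lisse sheaf on it contributes to $\bH^i$ only for $i\ge r$. Hence, in positive weight, $\bH^0$ and $\bH^1$ vanish on all our sheaves.

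Call an element of $\kappa^{j,c}(m)$ \emph{primitive} if, as a germ of $\cE_m^{j,c}$ at the origin, it is supported on the smallest stratum. By the preceding paragraph, the primitive elements inject into $\bH^2(\cE^{j,c}_m)$.

\subsection{Reduction to primitive elements}
We use the following observation twice. Suppose that a germ at the origin has a nonzero component, on some nearby stratum, in a summand of \eqref{stalk}. Let some of the plain clusters with $(j_x,c_x)=(0,0)$ collide. By transitivity of cospecialization, the plain $\kappa^{0,0}$ is then nonzero in their total degree and total weight.

\begin{lemma}\label{zero}
The plain $\kappa^{0,0}$ vanishes in weights greater than $\rho_0$.
\end{lemma}
\begin{proof}
Every component of $\cY(m)$ surjects onto its base. So a nonzero germ of $\cF^0_m$ at the origin remains nonzero at the generic point of $Z_m$. There every cluster has degree one and weight at most $\delta$. If the total weight exceeds $\rho_0$, then at least $m_0$ clusters have positive weight. Letting $m_0$ of them collide contradicts Proposition \ref{comp}.
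\end{proof}

Let $S(j,c)$ be the statement that $\kappa^{j,c}$ has no nonzero primitive element of weight greater than $\alpha j+\beta c+\gamma$. The plain $S(0,0)$ is neither claimed nor used.

\begin{lemma}\label{prim}
Suppose that $S(j',c')$ holds for all $j'\le j$ and $c'\le\min(c,1)$, apart from the plain $S(0,0)$. Then:
\begin{itemize}
\item[(i)] for $c\leq1$, $\kappa^{j,c}$ vanishes in weights greater than $\alpha j+\beta c+\gamma+\rho_0$;
\item[(ii)] $\bH^i(\cE^{j,c}_m)$ vanishes in weights greater than $\alpha j+\beta c+\gamma+i\rho_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a nonzero germ and a generic point of its support. There it is killed by all cospecializations to larger strata, so it lies in a sum of tensor products of primitive spaces. Choose a nonzero summand. Its plain factors of type $(0,0)$ have total weight at most $\rho_0$, by the observation above and Lemma \ref{zero}. The other factors have total weight at most $\alpha j+\beta c+\gamma$. This is (i). For (ii), apply (i) and Lemma \ref{zero} to each factor of \eqref{stalk} on the strata with at most $i$ clusters.
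\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem \ref{stab}]
By induction on $j$ we prove $S(j,0)$, $S(j,1)$, and
\begin{equation}\label{Ebound}
E^{i,j}_m=0\quad\text{in weights greater than }\alpha j+\beta i+\gamma,\quad\text{for all }i\geq0.
\end{equation}
The theorem then follows from Lemma \ref{prim}(i), since $\beta+\rho_0\le\alpha$.

Take first $c=0$ and then $c=1$, omitting $(j,c)=(0,0)$ in the plain case. Work in a weight $\rho>\alpha j+\beta c+\gamma$, and consider the spectral sequence
\[
E^{i,j}_m\Longrightarrow\bH^{i+j}(Z_m,\cK_m).
\]
We have $\delta m\ge\rho>\delta(j+2+c+\nu)$. By Proposition \ref{fact}(ii), the abutment vanishes in degree $j+2+c$. No differential enters $E^{2+c,j}_m$, because the columns $i=0,1$ vanish. The differentials leaving it land in $E_m^{2+c+r,\,j-r+1}$ with $r\ge2$. These groups vanish by \eqref{Ebound} for smaller $j$, since
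\[
\alpha(j-r+1)+\beta(3+r)\le\alpha j .
\]
Thus $E^{2+c,j}_m=0$. By \eqref{les}, $\bH^{2+c}(\mathcal N^j_m)=0$.

For $c=0$, the group $\bH^2(\cE^{j,0}_m)$ injects into $\bH^2(\mathcal N^j_m)$, so $S(j,0)$ holds. For $c=1$, the vanishing of $\bH^3(\mathcal N^j_m)$ shows that the differential $\bH^2(\cE^{j,1}_m)\to\bH^4(\cE^{j,0}_m)$ is injective. Its target vanishes by Lemma \ref{prim}(ii), since $\beta\ge4\rho_0$. So $S(j,1)$ holds.

Lemma \ref{prim}(ii) now applies to $\cE^{j,c}_m$ for every $c$. Hence $\bH^i(\mathcal N^j_m)$ vanishes in weights greater than $\alpha j+\beta i+\gamma$. Since $2\beta\ge\delta a$, the bound \eqref{Ebound} follows from \eqref{les} by induction on $i$.
\end{proof}

\section{Proof of the main theorems}\label{s5}
\subsection{Proof of Theorem \ref{betti}}
Choose a unit for each class, and let $a$ and $\alpha$ be the largest of the corresponding constants. Choose $m_1=c_1(j+1)+c_2$, with $c_1$ depending only on the family and $k$, and $c_2$ also on $\mu$, so that:
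\begin{itemize}
\item Proposition \ref{compare} applies for $m\ge m_1-a$;
\item $N>s_k(\alpha(j+1)+\gamma)$ for $m\ge m_1$.
\end{itemize}
For $m<m_1$, the theorem follows from Proposition \ref{total}.

For $m\ge m_1$, decompose $H^j(Y_m)\cong H^j(m)$ by the number of labels in each class. There are at most $(\delta m+1)^{s_k}$ summands. In each summand, some class has more than $\alpha(j+1)+\gamma$ labels. Applying Theorem \ref{stab} repeatedly, we embed the summand in $H^j(m')\cong H^j(Y_{m'})$ for some $m_1-a\le m'<m_1$. By Proposition \ref{total},
\[
\dim H^j(Y_m)\le(\delta m+1)^{s_k}B_0^{m_1}.
\]
So we may take $B=B_0^{c_1}$.\qed

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
We first count split places. There is a finite \'etale cover $D''\to D'$, independent of $k$, such that a simple zero $v$ of $\Delta(f)$ is split whenever $f(v)$ lifts to a rational point of $D''$. It records a branch of the node and a boundary point of the normalized cover of bases of $L_1$.

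By Lang--Weil, a proportion $\gg q^{-\deg v}$ of the residues of $f$ at $v$ lift in this way, whenever $\deg v$ is large and divisible by $(\deg(D''/D'))!$. The implied constant depends only on the family. For places of degree at most $d/2$, these events are pairwise independent. By Chebyshev's inequality, there is a $c_0>0$, depending only on the family, such that all but a proportion $O(1/\log d)$ of the $f\in\mathcal A_d$ have at least $2c_0\log d$ such places.

By Lemma \ref{sizes}(iii), choose $k$ with
\[
c_0\,r_k\log\ell\ge s_k+1 .
\]
This fixes $G$ and $B$. Take $p_0>4B^2$ large enough for all the preceding constructions, and fix $q$ of characteristic at least $p_0$.

Let $\varepsilon>0$. By Poonen \cite[Lemma 7.1]{Poo03}, the upper density of the $f$ for which $\Delta(f)$ is divisible by the square of a prime of degree at least $r$ tends to $0$ as $r\to\infty$. We can therefore choose a finite set of places and a bound such that, outside a set of upper density $\varepsilon$, the discriminant $\Delta(f)$ is squarefree away from these places, has bounded order at each of them, and is a unit at one of them. Such $f$ have only finitely many types.

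Fix one of these types. Apart from $O(\#\mathcal A_d/\log d)$ exceptions, the $f$ of this type have $\omega(f)\ge c_0\log d$, and hence $\ell^{r_k\omega(f)}\ge d^{s_k+1}$. By Corollary \ref{count}, only $O(\#\mathcal A_d/d)$ of these have a weakly locally soluble $G$-covering. So the upper limit in Theorem \ref{main1} is at most $\varepsilon$. Since $\varepsilon$ is arbitrary, Theorem \ref{main1} follows.

Theorem \ref{main2} follows from Theorem \ref{main1} and Lemma \ref{stix}. A point over the perfect closure of $K$ would give a splitting of \eqref{fes}, so for these curves both sides of the section conjecture are empty.\qed

\end{document}
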